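\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clry}[thm]{Corollary}
\newtheorem{deft}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Rad}{\mathcal{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Logarithmic stability with partial data]{Logarithmic stability for the Calder\'on problem with partial data and for the local Radon transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

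\begin{abstract}
We show that a bounded potential depends on the partial Dirichlet-to-Neumann map of Kenig, Sj\"ostrand and Uhlmann with a logarithmic modulus of continuity, on the whole domain and in every dimension $n\ge3$. The estimates known in this setting, and in that of Bukhgeim and Uhlmann, involve two logarithms. We also find the optimal exponent in the estimate of Caro, Dos Santos Ferreira and Ruiz for the Radon transform with restricted data.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article sharpens the two groups of estimates in the paper \cite{CDR1} of Caro, Dos Santos Ferreira and Ruiz. For the Radon transform with restricted data we double their exponent, and this is optimal. For the inverse boundary value problem with partial data we replace their log-log modulus by a single logarithm. The latter is our main contribution.

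Let $\Omega\subset\R^n$, $n\ge3$, be a bounded open set with smooth boundary and exterior normal $\nu$, and let $q\in L^\infty(\Omega)$. If $0$ is not a Dirichlet eigenvalue of $-\Delta+q$, the Dirichlet-to-Neumann map $\Lambda_q$ sends $u|_{\partial\Omega}$ to $\partial_\nu u|_{\partial\Omega}$ for each $H^1$ solution of $(-\Delta+q)u=0$. In the partial data problem the inputs are supported in a set $B\subset\partial\Omega$ and the outputs are read on a set $F$. The distance between two such measurements is
\[
\eps=\|\Lambda_{q_1}-\Lambda_{q_2}\|_{B\to F}=\sup\big|\langle(\Lambda_{q_1}-\Lambda_{q_2})f\,|\,g\rangle\big|,
\]
where $f,g$ are unit vectors of $H^{1/2}(\partial\Omega)$ supported in $B$ and $F$ respectively. A point $x_0$ and a direction $\xi$ determine the faces
\begin{align*}
\partial\Omega_\pm(x_0)&=\{x\in\partial\Omega:\pm\ip{x-x_0}{\nu(x)}\ge0\},\\
\partial\Omega_\pm(\xi)&=\{x\in\partial\Omega:\pm\ip{\xi}{\nu(x)}\ge0\}.
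\end{align*}
Bukhgeim and Uhlmann \cite{BU} proved that $\eps=0$ implies $q_1=q_2$ when $B=\partial\Omega$ and $F$ is a neighbourhood of $\partial\Omega_-(\xi)$. Kenig, Sj\"ostrand and Uhlmann \cite{KSU} proved it when $F$ and $B$ are neighbourhoods of $\partial\Omega_-(x_0)$ and $\partial\Omega_+(x_0)$, with $x_0$ outside the convex hull of $\overline\Omega$.

With full data the modulus of continuity is a negative power of $|\log\eps|$, by Alessandrini \cite{A}, and Mandache \cite{Ma} showed that no better type of modulus is possible. For the data of \cite{BU}, Heck and Wang \cite{HW1} obtained a power of $\log|\log\eps|$; see also \cite[Theorem 1.3]{CDR1} and \cite{CKS}. For the data of \cite{KSU}, a log-log estimate was proved near the penumbra for $n=3$ in \cite[Theorem 1.4]{CDR1}, and then on all of $\Omega$, with $B=\partial\Omega$, in \cite{CDR2}. A single logarithm is known under further assumptions, such as a flat or spherical inaccessible boundary \cite{HW2}, or coefficients which are given near the boundary \cite{AK}. Heck and Wang \cite{HW2} expected it to be the correct modulus with partial data. The question of whether the second logarithm is necessary is recorded as open in \cite{BR}.

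As in \cite{CDR1}, let $\mathcal K(M,\lambda,p)$ be the set of potentials with $\|q\|_{L^\infty}+\|q\mathbf 1_\Omega\|_{W^{\lambda,p}(\R^n)}\le M$.

\begin{thm}\label{main}
Let $\Omega\subset\R^n$, $n\ge3$, be a bounded open set with smooth boundary, and let $x_0$ lie outside the convex hull of $\overline\Omega$. Let $F,B\subset\partial\Omega$ be open neighbourhoods of $\partial\Omega_-(x_0)$ and $\partial\Omega_+(x_0)$. Given $M>0$ there are $C,\theta>0$ such that
\begin{equation}\label{mainH}
\|(q_1-q_2)\mathbf 1_\Omega\|_{H^{-1}(\R^n)}\le C|\log\eps|^{-\theta}
\end{equation}
whenever $\|q_j\|_{L^\infty}\le M$, $0$ is not a Dirichlet eigenvalue of $-\Delta+q_j$, and $\eps\le1/2$. If also $q_1,q_2\in\mathcal K(M,\lambda,p)$, with $1\le p<\infty$ and $0<\lambda<1$, then
\begin{equation}\label{mainL}
\|q_1-q_2\|_{L^p(\Omega)}\le C_{\lambda,p}|\log\eps|^{-\theta\lambda}.
\end{equation}
\end{thm}

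Taking $x_0=-R\xi$ with $R$ large gives the case of illumination from infinity.

\begin{clry}
The same estimates hold if $F$ and $B$ are open neighbourhoods of $\partial\Omega_-(\xi)$ and $\partial\Omega_+(\xi)$ for one direction $\xi$.
\end{clry}

By \cite{Ma}, the modulus is optimal up to the value of $\theta$. We do not determine the best $\theta$, and we do not treat data on an arbitrary boundary patch.

For the Radon transform, let $\Rad_{y_0}f(s,\omega)$ be the integral of $f$ over the hyperplane $\ip{x-y_0}{\omega}=s$. For $\omega_0\in\Sph^{n-1}$ and $0<\beta\le1$ put $\Gamma=\{\omega\in\Sph^{n-1}:\ip{\omega}{\omega_0}^2>1-\beta^2\}$.

\begin{thm}\label{radon}
Let $n\ge2$, $1\le p<\infty$, $0<\lambda\le1$ and $\alpha>0$. Let $f\in L^1(\R^n)$ be supported in $\{\ip{x-y_0}{\omega_0}\le0\}$, with
\[
\|\Rad_{y_0}f\|_{L^1(\R\times\Sph^{n-1})}\le M,\qquad \|f-f(\cdot-y)\|_{L^p}\le M|y|^\lambda\quad(y\in\R^n).
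\]
If $\|\Rad_{y_0}f\|_{L^1((-\alpha,\alpha)\times\Gamma)}\le\delta\le1/2$, then
\[
\|f\|_{L^p(B(y_0,\alpha\beta/256))}\le C|\log\delta|^{-\lambda},\qquad C=C(n,p,\lambda,\alpha,\beta,M).
\]
If $\beta<1$, the exponent $\lambda$ cannot be increased.
\end{thm}

Theorem 2.5 of \cite{CDR1} has the exponent $\lambda/2$, on the smaller ball of radius $\alpha/(8\cosh(8\pi/\beta))$. In the plane, for H\"older functions supported inside a parabola, Andersson and Boman \cite{AB} reached the exponent $\lambda$ up to a factor $(\log|\log\delta|)^\lambda$. For general instability results see \cite{KRS}.

Theorem \ref{main} does not follow from Theorem \ref{radon}. The log-log proofs first recover part of an integral transform of $q_1-q_2$, with an error which is already logarithmic, and analytic continuation then costs a second logarithm. We carry out the continuation first. It is applied to the operator $T$ which turns a solution $u$ of the first equation into a near solution $u+Tu$ of the second. We show that $Tu(y)$ depends, up to an exponentially small error, only on $u$ in a ball about $y$ of radius $|\log\eps|^{-c}$.

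The idea of confining such a transfer of solutions to shrinking balls comes from the manuscript \cite{O}, which proves uniqueness for smooth metrics from one boundary patch; see also \cite{CJLT}. There the main tool is a coercive estimate on moving spheres. Here we use the weights of \cite{KSU}, which show that $Tu(y)$ only sees a pointed cone with vertex $y$. This yields a Harnack inequality for the radius of dependence, much as a holomorphic function with values in a sector satisfies one. A Harnack chain then reaches the boundary with polynomial losses. No result of \cite{O} is used.

Section \ref{s:radon} proves Theorem \ref{radon}. Section \ref{s:transfer} introduces $T$, Section \ref{s:carriers} proves the Harnack inequality, and Section \ref{s:prop} localises $T$ throughout the domain. Theorem \ref{main} is proved in Section \ref{s:end}.

\section{The sharp estimate for the local Radon transform}\label{s:radon}

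\begin{proof}[Proof of Theorem \ref{radon}]
We may take $y_0=0$, $\omega_0=e_n$, $\alpha=1$, and assume that $\tau=|\log\delta|$ is large. Write $x=(x',x_n)$. Fix a Schwartz function $\psi$ on $\R^{n-1}$ with $\widehat\psi$ supported in the unit ball, and $g\in C_0^\infty(-1,0)$, both of integral one. Put
\[
\phi(x)=c_\tau\tau^n\psi(\tau x')g(\tau x_n)\e^{-\tau|x'|^2},\qquad u=\phi*f,
\]
where $c_\tau\to1$ is chosen so that $\int\phi=1$. Then $u=0$ for $x_n\ge0$ and $\|f-u\|_{L^p}\le C\tau^{-\lambda}$. In the variable $\zeta'$, $\widehat\phi$ is the convolution of a Gaussian with $\widehat\psi(\cdot/\tau)$. Hence, for $|\im\zeta|\le\tau$,
\[
|\widehat\phi(\zeta)|\le \tau^C(1+|\zeta_n|/\tau)^{-n-1}\exp\frac{|\im\zeta|^2-(|\re\zeta'|-\tau)_+^2}{4\tau}.
\]
By the Fourier slice theorem,
\[
u(x)=(2\pi)^{-n}\iint\Big(\int_0^\infty\e^{i\sigma(\ip x\omega-s)}\widehat\phi(\sigma\omega)\sigma^{n-1}\,\dd\sigma\Big)\Rad_0f(s,\omega)\,\dd s\,\dd\omega .
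\]
Let $|x|\le1/2$. The region $\omega\in\Gamma$, $|s|<1$ contributes at most $\tau^C\delta$. If $\omega\notin\Gamma$ then $|\omega'|\ge\beta$, so the range $\sigma\ge2\tau/\beta$ contributes at most $\tau^C\e^{-\tau/4}$. If $\omega\in\Gamma$ and $\pm s\ge1$, move the $\sigma$ contour to $[0,\mp i\tau]\cup(\mp i\tau+\R_+)$. The horizontal part contributes at most $\tau^C\e^{-\tau/2+\tau/4}$.

Let $u_1$ be the sum of what remains, namely the range $\sigma\le2\tau/\beta$ for $\omega\notin\Gamma$, and the vertical segments. It is holomorphic in $x_n$, and
\[
|u_1|\le\tau^C\e^{2\tau|\im x_n|/\beta}\qquad(|x'|\le1/4,\ x_n\in\C,\ |x_n|\le1/4).
\]
So $|u_1|\le\tau^C\e^{\tau/16}$ on the disc $|x_n|\le\beta/32$. On the slit $[0,\beta/32]$, where $u=0$, we have $|u_1|\le\tau^C\e^{-\tau/4}$. For $|x_n|\le\beta/256$ the harmonic measure of the slit is at least $1-\frac4\pi\arctan8^{-1/2}>1/2$. The two-constants theorem gives $|u|\le\tau^C\e^{-\tau/16}$ on $B(0,\beta/256)$, and the estimate follows.

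For optimality we refine an example in \cite{AB}. Fix two concentric balls in $B(0,\beta/256)\cap\{x_n<0\}$. By \cite[Theorem 1.4.2]{Ho} there are cutoffs $\chi_K$, equal to $1$ on the smaller ball and supported in the larger, with $|\partial^\gamma\chi_K|\le(CK)^{|\gamma|}$ for $|\gamma|\le K$. Let $N=AK$ and $f=N^{-\lambda}\e^{iNx_1}\chi_K$. The a priori bounds hold uniformly in $K$, and $\|f\|_{L^p}\ge cN^{-\lambda}$. For $\omega\in\Gamma$ the projection of $e_1$ on $\omega^\perp$ has length at least $(1-\beta^2)^{1/2}$. Integrating by parts $K$ times in that direction gives $|\Rad_0f(s,\omega)|\le C\e^{-K}$, if $A$ is a large constant.
\end{proof}

\section{The transfer operator}\label{s:transfer}

\subsection{The partial data map}
We may assume that $\Omega$ is connected. Extend $q_j$ by zero and put $P_j=-\Delta+q_j$, $q=q_1-q_2$. Let
\[
\ell_z(x)=\pm\log|x-z|,\qquad\ell=\ell_{x_0},\qquad\omega(x)=\nabla\ell(x)/|\nabla\ell(x)|.
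\]
The argument will be run once for each sign. With the minus sign we exchange the names of $(q_1,B)$ and $(q_2,F)$. This does not change $\eps$, since the maps $\Lambda_{q_j}$ are symmetric. In both cases $B\supset\{\partial_\nu\ell\ge0\}$ and $F\supset\{\partial_\nu\ell\le0\}$.

Choose small smooth functions $b_1,b_2\ge0$ on $\partial\Omega$, supported in $B$ and $F$ and positive on these two faces respectively. Let $\Omega_j\supset\Omega$ be bounded by $\{x+b_j(x)\nu(x)\}$. The compact sets $Y_j=\{b_j=0\}=\partial\Omega_j\cap\overline\Omega$ are disjoint. The set $\Omega_0=\Omega_1\cap\Omega_2$ is connected and contains $\overline\Omega\setminus(Y_1\cup Y_2)$. The two faces meet, at the contact points of a supporting hyperplane through $x_0$, so we can fix a ball $U_0\Subset\Omega_0\setminus\overline\Omega$.

Fix also neighbourhoods $\Sigma_j$ of $Y_j$ in $\partial\Omega_j$ and a ball $Z=\overline B(x_0,\delta_0)$, disjoint from the convex hull of $\overline{\Omega_1\cup\Omega_2}$, such that $\partial_\nu\ell_z<0$ on $\overline\Sigma_1$ and $\partial_\nu\ell_z>0$ on $\overline\Sigma_2$ for all $z\in Z$. Define
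\begin{align*}
X_j&=\{H\in H^2(\Omega_j)\cap H^1_0(\Omega_j):\partial_\nu H=0\text{ off }\Sigma_j,\ H=0\text{ in }U_0\},\\
S_j&=\Big\{u\in L^2(\Omega_j):\int u\,P_jH=0\text{ for all }H\in X_j\Big\}.
\end{align*}
The spaces $X_j$ are stable under multiplication by smooth functions. We write $\|\cdot\|_W$ for the norm of $L^2(W)$ and
\[
\|\e^\varphi H\|_{1,W}=\|\e^\varphi(|H|+|\nabla H|)\|_W,
\]
omitting $W$ when it is the whole domain.

We use three known inequalities. The first is the boundary Carleman estimate of \cite[Section 3]{KSU}. For $z\in Z$, $t\ge0$ and $H\in X_1$ it gives
\begin{equation}\label{carl}
t\|\e^{t\ell_z}H\|+\|\e^{t\ell_z}H\|_1+t^{1/2}\|\e^{t\ell_z}\partial_\nu H\|_{\Sigma_1}\le C\|\e^{t\ell_z}P_1H\|,
\end{equation}
and the same on $X_2$ with $-\ell_z$, $P_2$, $\Sigma_2$. (Bounded values of $t$ follow from one large value.) In particular $P_jX_j$ is closed in $L^2$, and so it is the annihilator of $S_j$.

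The second is the interior form of that estimate,
\begin{equation}\label{loc}
\|\e^{t\phi}H\|_1\le C\|\e^{t\phi}P_jH\|,\qquad t\ge0,
\end{equation}
for $H\in H^2$ supported in a fixed compact set on which $\phi$ is smooth. Here $\phi=\pm\log|x-z|$, or $\phi=\ip a{\kappa(x)}$ with $|a|=1$ and $\kappa$ in a compact family of M\"obius maps. The last case reduces to a linear weight by the Kelvin transform.

The third is the three-ball inequality (see \cite{ARRV}): for some $\vartheta\in(0,1)$,
\begin{equation}\label{three}
\|H\|_{1,B_{3/4}}\le C\big(\|H\|_{B_{1/2}}+\|P_jH\|_{B_1}\big)^{\vartheta}\big(\|H\|_{B_1}+\|P_jH\|_{B_1}\big)^{1-\vartheta}.
\end{equation}

\begin{lem}\label{T}
There is a linear map $T:S_1\to X_2$ with $\|P_2Tu-qu\|\le C\eps\|u\|$.
\end{lem}

\begin{proof}
Let $u\in S_1$. Take $\chi$ equal to $1$ near $\overline\Omega$ and to $0$ near $\overline U_0\cup(\partial\Omega_1\setminus\Sigma_1)$. For $H\in H^2\cap H^1_0(\Omega_1)$ we have $\chi H\in X_1$, so $|\int\chi u\,\Delta H|\le C\|u\|\|H\|_1$. Hence $\chi u\in H_0^1(\Omega_1)$, with norm at most $C\|u\|$. Thus $u$ is an $H^1$ solution of $P_1u=0$ in $\Omega$ with trace supported in $B$. The same applies to $v\in S_2$, with $P_2$ and $F$. Alessandrini's identity now gives $|\int quv|\le C\eps\|u\|\|v\|$. Define $P_2Tu$ as the orthogonal projection of $qu$ on $P_2X_2$. The remainder is $\bar v$ for some $v\in S_2$, and $\|v\|^2=\int quv$.
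\end{proof}

From now on $\tau$ is a large number with $\eps\le\e^{-\tau^2}$. Our aim is to prove $\|q\|_{H^{-1}}\le C\tau^{-c}$. We write $A\lesssim A'$ for $A\le\tau^CA'$. Constants depend only on the geometry, on $M$ and on the parameters fixed in each statement. The lengths called $h,d,r,s$ below are at least $\tau^{-1/4}$, so rescaling \eqref{loc} and \eqref{three} costs only powers of $\tau$. All the weights applied to $u$ and $Tu$ are $O(\tau)$. The error in Lemma \ref{T} is therefore negligible in every weighted estimate, and we do not display it.

\subsection{Carleman pairs}
For $y\in\Omega_0$ and a bounded real function $\varphi$ on $\Omega_1$, set
\[
[u]_y=\|Tu\|_{1,B(y,1/\tau)},\qquad N_y(\varphi)=\sup\{[u]_y:u\in S_1,\ \|\e^{-\varphi}u\|\le1\},
\]
where $Tu$ is extended by zero. Then $N_y$ is increasing and $N_y(\varphi+c)=\e^cN_y(\varphi)$.

Let $\mathcal L$ be a linear form on $S_1$ with $|\mathcal Lu|\le[u]_y$. We say that $f\in L^2(\Omega_1)$ \emph{represents} $\mathcal L$ if $\mathcal Lu=\int fu$. The representatives form a coset of $P_1X_1$. By the Hahn--Banach theorem, $N_y(\varphi)\le N$ if and only if every such $\mathcal L$ has a representative with $\|\e^\varphi f\|\le N$.

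We call $(\varphi,\psi)$ a \emph{Carleman pair} if $\psi\le\varphi$ and $\|\e^\psi H\|_1\lesssim\|\e^\varphi P_1H\|$ on $X_1$. The next lemma, an argument of Cousin type, combines a family of weights into one.

\begin{lem}\label{patch}
Let $(\varphi_\xi,\psi_\xi)$ be Carleman pairs, uniformly in $\xi\in\Omega_1$, with $|\varphi_\xi-\varphi_{\xi'}|+|\psi_\xi-\psi_{\xi'}|\lesssim|\xi-\xi'|$. Then the diagonal weight $\psi(x)=\psi_x(x)$ satisfies $N_y(\psi)\lesssim\sup_\xi N_y(\varphi_\xi)$.
\end{lem}

\begin{proof}
Call the supremum $N$. Cover $\overline\Omega_1$ by $\lesssim1$ balls $B_i=B(\xi_i,\tau^{-C})$, with $C$ so large that the weights change by at most $1$ when $\xi$ moves by $2\tau^{-C}$. Let $\chi_i$ be a subordinate partition of unity with first and second derivatives $\lesssim1$. Represent $\mathcal L$ by $f_i$ with $\|\e^{\varphi_{\xi_i}}f_i\|\le N$, and write $f_i-f_1=P_1H_i$ with $H_i\in X_1$. Then
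\[
f=f_1+P_1\sum\chi_iH_i=\sum\chi_if_i+\sum[P_1,\chi_i]H_i
\]
represents $\mathcal L$. Since $\sum\chi_i=1$, on $B_k$ we may replace $H_i$ by $H_i-H_k$ in the last sum. If $B_i$ meets $B_k$, then $\|\e^{\psi_{\xi_k}}(H_i-H_k)\|_1\lesssim\|\e^{\varphi_{\xi_k}}(f_i-f_k)\|\lesssim N$. Hence $\|\e^\psi f\|\lesssim N$.
\end{proof}

\begin{lem}\label{path}
Fix $L\ge1$. Consider a path from $x$ to $x'$ of length at most $Lh$, whose $h$-neighbourhood $W$ lies in $\Omega_1$. Assume that $\ell\ge t+h/L$ on $B(x',h)$, or else that $B(x',h)\subset U_0$ and $t=+\infty$. Then for $k\ge1$ and $H\in X_1$,
\[
\|H\|_{1,B(x,h/2)}\lesssim\e^{Ck}\|P_1H\|_W+\e^{-k}\|\e^{Ck(\ell-t)_+/h}P_1H\|.
\]
\end{lem}

\begin{proof}
Iterating \eqref{three} along the path and using Young's inequality,
\[
\|H\|_{1,B(x,h/2)}\lesssim\e^{C_1k}\big(\|P_1H\|_W+\|H\|_{B(x',h)}\big)+\e^{-k}\|H\|_W .
\]
The last norm is at most $C\|P_1H\|$. In the second case $H=0$ on $B(x',h)$. In the first, \eqref{carl} with parameter $\mu=L(C_1+1)k/h$ gives $\|H\|_{B(x',h)}\le C\e^{-(C_1+1)k}\|\e^{\mu(\ell-t)}P_1H\|$.
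\end{proof}

A local Carleman weight can be completed to a Carleman pair.

\begin{lem}\label{extend}
Write $B_\varrho=B(z,\varrho)$, let $B_{2r}\subset\Omega_1$, and put $\Theta=1+(\ell-\ell(z))_+/r$. Suppose that $\|\e^\phi H\|_1\lesssim\|\e^\phi P_1H\|$ for $H$ compactly supported in $B_r$. Suppose also that $|\phi-b|\le k$ on $B_r\setminus B_{r/8}$, where $b\in\R$ and $k/\log\tau$ is large enough. Then
\[
\varphi=\begin{cases}\phi&\text{on }B_{r/8},\\ b+C_*k\Theta&\text{elsewhere},\end{cases}\qquad
\psi=\begin{cases}\phi&\text{on }B_{r/2},\\ b+k\Theta&\text{elsewhere}\end{cases}
\]
form a Carleman pair, where $C_*\ge1$ depends only on the geometry and on $M$. The same holds on $X_2$, with $P_2$ and $-\ell$.
\end{lem}

\begin{proof}
Let $I=\|\e^\psi H\|_{1,B_{r/2}}$, $I'=\|\e^\psi H\|_{1,\Omega_1\setminus B_{r/2}}$ and $Q=\|\e^\varphi P_1H\|$. The local estimate, applied to a cutoff of $H$, gives $I\lesssim Q+I'$.

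Take $\chi\in C_0^\infty(B_{r/4})$ equal to $1$ on $B_{r/8}$. Apply Lemma \ref{path} to $(1-\chi)H$, with $h=r/100$, $t=\sup_{B_{r/4}}\ell$, a large multiple of $k$, and paths running on spheres about $z$ to the point where $\ell$ is largest. This gives
\[
\|\e^{3k\Theta}H\|_{1,B_{r/2}\setminus B_{r/3}}\lesssim\|\e^{C_*k\Theta}P_1H\|_{\Omega_1\setminus B_{r/8}}+\|H\|_{1,B_{r/4}\setminus B_{r/8}}.
\]
Adding \eqref{carl} for the parameters $0$ and $3k/r$ shows that $(3k\Theta,3k\Theta)$ is a Carleman pair. Applying this to $H$, cut off in $B_{r/2}\setminus B_{r/3}$, extends the last bound to $\Omega_1\setminus B_{r/2}$. Multiplying by $\e^b$ we get $\e^{2k}I'\lesssim Q+\e^kI$. Thus $I'\lesssim Q+\e^{-k}I$, and the last term is absorbed.
\end{proof}

\section{Carriers and a Harnack inequality}\label{s:carriers}

\subsection{Carriers}
We borrow the following term from the theory of analytic functionals. Put $J=\frac1{10}\log_2\tau$.

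\begin{deft}
A closed set $K$ \emph{carries} $y$ at scale $d$ and level $j\in[0,J]$ if $N_y(\mu D_K)\le\tau^j$, where
\[
\mu=2^{-j}\tau,\qquad D_K(x)=\min\big\{\dist(x,K),\ d+(\ell(x)-\ell(y))_+\big\}.
\]
\end{deft}

The letter $\mu$ will denote the slope attached to the level in use. Constants never depend on $j$, and no assertion is made at levels above $J$. We may enlarge $K$, raise $j$ or reduce $d$. Multiplying $d$ by $L\ge1$ costs $\log_2L$ levels.

Suppose that $K\subset B(y,Ld)$ carries $y$. Let $\varphi$ be $c\mu$-Lipschitz on the $d/L$-neighbourhood of $K$, and let $|\varphi|\le c\mu(d+(\ell-\ell(y))_+)$ everywhere. If $c=c(L)$ is small then $\varphi\le\max_K\varphi+\mu D_K$, so
\begin{equation}\label{use}
N_y(\varphi)\le\tau^j\exp\big(\max\nolimits_K\varphi\big).
\end{equation}

\begin{lem}\label{cone}
Every $y\in\Omega_0$ is carried, at a fixed level and at all scales, by a set $\mathcal C_y\subset\{\ell\le\ell(y)\}$ such that, for a fixed $\beta\in(0,1/10]$,
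\begin{equation}\label{pointed}
\ip{x-y}{\omega(y)}\le-2\beta|x-y|\qquad\text{on }\mathcal C_y\cap B(y,\delta_0).
\end{equation}
\end{lem}

\begin{proof}
Let $m(x)=\pm(|x-x_0|^2-|y-x_0|^2)+2\delta_0|x-y|$ and $\mathcal C_y=\{m\le0\}$. Expanding the square gives \eqref{pointed}. Near $\overline\Omega_1$ the derivative of $m$ along $\omega$ is bounded below by a positive constant, so $m_+\ge c\dist(\cdot,\mathcal C_y)$ on $\Omega_1$.

For $z\in Z$ and $0\le t\le\tau$ let $\varphi=t(\ell_z-\ell_z(y))$. Estimate \eqref{carl} on $X_2$, applied to $Tu$, gives $N_y(\varphi)\le C$. On $X_1$ it shows that $(\varphi,\varphi)$ is a Carleman pair. Apply Lemma \ref{patch} with
\[
z(\xi)=x_0\mp\frac{\delta_0(\xi-y)}{\max(|\xi-y|,1/\tau)},\quad
t(\xi)=\min\big\{\tau,\tau^2(\ell_{z(\xi)}(\xi)-\ell_{z(\xi)}(y))_+\big\}.
\]
If $|x-y|\ge1/\tau$ then $\pm(|x-z(x)|^2-|y-z(x)|^2)=m(x)$. So the diagonal weight is at least $c\tau m_+-C$.
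\end{proof}

Next we remove from one carrier a part which misses another.

\begin{lem}\label{cut}
Fix $L\ge1$ and let $h\le d$. Let $K_1,K_2$ carry $y$ at scale $d$ and level $j$. Let $O\subset B(y,Lh)$ be an open ball whose $2h$-neighbourhood lies in $\Omega_1\setminus K_2$, and let $K$ be a closed set containing $y$ and $K_1\setminus O$. Assume that for each $x\in\partial O$ one of the following holds.
\begin{itemize}
\item[(i)] $B(x,h)\subset K$.
\item[(ii)] There is a path from $x$ to some $x'$, of length at most $Lh$, whose $2h$-neighbourhood lies in $\Omega_1\setminus(K_1\cup K_2)$. Moreover $B(x',h)\subset U_0$, or $\ell\ge h/L+\sup_{K_1\cup K_2\cup\{y\}}\ell$ on $B(x',h)$.
\end{itemize}
Then $K$ carries $y$ at scale $d$ and level $j+C$.
\end{lem}

\begin{proof}
Represent $\mathcal L$ by $f_i$ with $\|\e^{\mu D_{K_i}}f_i\|\le\tau^j$, and write $f_1-f_2=P_1H$. Let $\chi$ equal $1$ on $O$ and be supported in its $h/2$-neighbourhood. Another representative is
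\begin{equation}\label{glue}
f=f_1-P_1(\chi H)=(1-\chi)f_1+\chi f_2-[P_1,\chi]H.
\end{equation}
We show that each of the three terms is $\lesssim\tau^j$ for the weight $c\mu D_K$.

Off $O$ we have $\dist(\cdot,K)\le(1+L)\dist(\cdot,K_1)$. Indeed, a shortest segment to $K_1$ which does not meet $K$ must cross $\partial O$ at a point of type (ii). Its length is then at least $2h$, while the crossing point is within $Lh$ of $y\in K$. This handles the first term. On $\supp\chi$ we have $D_{K_2}\ge h$ and $D_K\le(L+1)h$, which handles the second.

The third term is supported in the balls $B(x,h/2)$, $x\in\partial O$. In case (i), $D_K=0$ there and $\|H\|_1\le C\tau^j$. In case (ii) use Lemma \ref{path} with $k=c\mu h$. We have $\|P_1H\|_W\le2\tau^j\e^{-\mu h}$ and $(\ell-t)_+\le CD_{K_i}$, so $\|H\|_{1,B(x,h/2)}\lesssim\tau^j\e^{-c\mu h}$.
\end{proof}

The factor $\tau^j$ is too large for the final step. A Phragm\'en--Lindel\"of argument reduces it to a fixed power.

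\begin{lem}\label{PL}
There is $C$ with the following property. Suppose that $\overline B(y,h)$ carries $y$ at scale $d$ and level $J$, that $B(y,d)\subset\Omega_0$, and that $h'=h(\log\tau)^C\le d$. Then
\[
[u]_y\le\tau^C\|u\|_{B(y,h')}+\e^{-\sqrt\tau}\|u\|,\qquad u\in S_1.
\]
\end{lem}

\begin{proof}
Assume that $N_y(\mu D_{\overline B(y,h)})\le N$, with $0\le\log N\le\log^2\tau$ and $\mu h\ge\tau^{3/5}$, as is the case initially. Form \eqref{glue} with $K_1=\overline B(y,h)$, $O=B(y,3h)$, and $f_2$ given by Lemma \ref{cone}, so that $\|f_2\|\lesssim1$. Apply Lemma \ref{path} with $t=\sup_{K_1}\ell$ and paths on $\partial O$ ending at $y+3h\omega(y)$. Along them $\|f_1\|_W\le N\e^{-\mu h}\le1$. So $\|H\|_{1,\supp\nabla\chi}\lesssim\e^{Ck}+\e^{-k}N$ for $1\le k\le\log^2\tau$. With $k=1+(\log N)/(C+1)$ this is $\lesssim N^{1-c}$. The term $(1-\chi)f_1$ has norm at most $N\e^{-\mu h/2}\le1$ for the weight $\frac\mu2D_{\overline B(y,4h)}$. Therefore
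\[
N_y\big(\tfrac\mu2D_{\overline B(y,4h)}\big)\le\tau^CN^{1-c}.
\]
After $O(\log\log\tau)$ repetitions $N$ is a fixed power of $\tau$. Outside twice the final ball the weight is at least $\tau^{3/5}$.
\end{proof}

\subsection{Shrinking a carrier}
For a unit vector $\omega$ and a small $\alpha>0$ let $E=\overline B(-\alpha\omega,1)$. Its support function is $\sigma_E(a)=|a|-\alpha\ip a\omega$. We consider carriers $y+\rho(y)E$ with $\log\rho$ slightly convex. For round balls this convexity has the wrong sign for a maximum principle. The shift of the centre compensates for it in the directions allowed by \eqref{pointed}.

\begin{lem}\label{geom}
There are $\alpha\in(0,\beta/20]$, $\delta\in(0,1/32]$ and $c_1,\eta_0>0$ with the following property. Let $\omega,\nu,a$ be unit vectors with $\ip a\omega\le-\beta/2$, let $0<h\le\eta_0$, and put
\[
\rho(y)=h\e^{\ip\nu y+\alpha^2|y|^2},\qquad
\kappa(x)=\frac{x+|x|^2\nu/2}{1+\ip\nu x+|x|^2/4},\qquad\phi_1=\ip a\kappa .
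\]
Then there is a M\"obius map $\tilde\kappa=\kappa+O(h)$ such that $\phi_2=\ip a{\tilde\kappa}$ satisfies
\begin{gather*}
\phi_1\le\phi_2\ \text{ on }B(0,\delta),\qquad\phi_2(0)=h(\sigma_E(a)-c_1),\\
\max_{y+\rho(y)E}\phi_1\le\phi_2(y)\quad\text{for }\delta/2\le|y|\le\delta .
\end{gather*}
\end{lem}

\begin{proof}
The map $\kappa$ is M\"obius, and $\kappa'(y)=O(y)/(1+\ip\nu y+|y|^2/4)$ with $O(y)$ orthogonal and $O(0)=I$. In the variable $Y=\kappa(y)$,
\[
\max_{y+\rho(y)E}\phi_1=\phi_1(y)+hg(Y)+O(h^2),\qquad g=g_0\big(1-\alpha\ip a{O(y)\omega}\big),
\]
where
\[
g_0=\frac{\e^{\ip\nu y+\alpha^2|y|^2}}{1+\ip\nu y+|y|^2/4}=1+\tfrac12\ip\nu Y^2+(\alpha^2-\tfrac14)|Y|^2+O(|Y|^3).
\]
Let $\Pi$ be a two-dimensional subspace containing $a$, and let $\nu^\perp$ be the component of $\nu$ normal to it. The trace of $g_0''(0)$ on $\Pi$ is $4\alpha^2-|\nu^\perp|^2$.

Suppose first that $\nu\in\Pi$, and identify $\Pi$ with $\C$ so that $\nu=1$. Then $\kappa(y)=y/(1+y/2)$ on $\Pi$, and $O(y)$ rotates $\Pi$ by the angle $2\arg(1-Y/2)$. This angle is harmonic and its gradient at $0$ has length one. So the trace on $\Pi$ of the Hessian of $\ip a{O\omega}$ at $Y=0$ equals $-\ip a\omega$. For general $\nu$ it equals $-\ip a\omega+O(|\nu^\perp|)$, by smooth dependence on $\nu$. Since $g_0'(0)=0$, we obtain
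\[
\tr_\Pi g''(0)\le-\tfrac12|\nu^\perp|^2+8\alpha^2+\alpha\ip a\omega+C\alpha|\nu^\perp|\le-\alpha\beta/4
\]
once $\alpha$ is fixed small enough. Thus $Q=g''(0)+\frac{\alpha\beta}8I$ has nonpositive trace on every such $\Pi$.

Let $b=Qa/2$ and consider the conformal vector field
\[
X(Y)=g(0)a+\lambda_0Y+AY+2\ip bYY-|Y|^2b,
\]
where the number $\lambda_0$ and the antisymmetric matrix $A$ are chosen so that $\ip aX$ has gradient $g'(0)$ at $0$. The Hessian $Q_0$ of $\ip aX$ satisfies $Q_0a=Qa$, and its restriction to $a^\perp$ is $-\ip{Qa}aI$. Hence $Q\le Q_0$, and $g\le\ip aX-c|Y|^2$ near $0$.

Take $\tilde\kappa=\exp(hX)\circ\kappa-c_1ha$. Then $\phi_2=\phi_1+h\ip aX-c_1h+O(h^2)$, and $g(0)=\sigma_E(a)\ge1-\alpha$. We fix $\delta$, then $c_1$, then $\eta_0$ small. A translation of size $O(h^2)$ adjusts the value at $0$.
\end{proof}

\begin{prop}\label{step}
There are $c_0,\eta_0,C>0$ with the following property. Let $B(y_0,2d)\subset\Omega_0$ and $h\le\eta_0d$. Let $\nu,\omega$ be unit vectors with $|\omega-\omega(y_0)|\le\beta$. Suppose that every $y\in B(y_0,d)$ is carried at scale $d$ and level $j$ by
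\[
y+h\exp\big(\ip\nu{y-y_0}/d+\alpha^2|y-y_0|^2/d^2\big)E .
\]
Then $y_0+(1-c_0)hE$ carries $y_0$ at scale $d$ and level $j+C$.
\end{prop}

\begin{proof}
Put $k=c\mu d$ with $c$ small. We use the coordinates $(x-y_0)/d$ and write $h$ for $h/d$. For $b=ta$, with $|a|=1$ and $0\le t\le k$, apply Lemma \ref{extend} to $\ip b\kappa$ on $B(0,16\delta)$, where $|\ip b\kappa|\le k$. We get Carleman pairs $(\varphi_b,\psi_b)$, equal to $(C_*k\Theta,k\Theta)$ off $B(0,8\delta)$. We claim that, after reducing $c_1$,
\begin{equation}\label{claim}
N_{y_0}(\varphi_b)\lesssim\tau^j\exp\big(h\sigma_E(b)-c_1h|b|\big).
\end{equation}

Suppose that $\ip a\omega\le-\beta/2$, and let $\|\e^{-\varphi_b}u\|\le1$. By \eqref{use} and Lemma \ref{geom}, $[u]_y\le\tau^j\e^{t\phi_2(y)}$ for $\delta/2\le|y|\le\delta$. Also $\|\e^{-t\phi_2}qu\|_{B(0,\delta)}\le2M$. Take $\chi\in C_0^\infty(B(0,\delta))$ equal to $1$ on $B(0,\delta/2)$. Estimate \eqref{loc} for the weight $-\phi_2$ gives $\|\e^{-t\phi_2}\chi Tu\|_1\lesssim\tau^j$, which implies \eqref{claim}.

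Suppose now that $\ip a\omega>-\beta/2$, and measure lengths in units of $h$. By \eqref{pointed}, the function $m(v)=\ip v\omega+\beta|v|$ is nonpositive on $\mathcal C_{y_0}$ near $0$. At $v_0=a-\alpha\omega\in\partial E$ it is at least $2\beta/5$, so $m\ge\beta/5$ on $O=B(v_0,\beta/10)$. Apply Lemma \ref{cut}, with a small constant in place of $h$, to $K_1=E$, $K_2=\mathcal C_{y_0}$ and
\[
K=\overline B(-\alpha\omega,1+2\delta')\setminus B(v_0,\beta/20),\qquad\delta'=10^{-4}\beta^2.
\]
The points of $\partial O$ in $B(-\alpha\omega,1+\delta')$ are of type (i). From any other point, move radially to the sphere $|v|=3$ and then along a great circle to $3\omega$. This path stays away from $E$, and $m$ does not decrease on it, so the point is of type (ii). Thus $K$ carries $y_0$ at level $j+C$. On $K$ we have $\ip av\le\sigma_E(a)-10^{-3}\beta^2$. Since $\kappa(x)=x+O(|x|^2)$, \eqref{use} gives \eqref{claim} if $\eta_0$ and $c$ are small.

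Finally subtract $h\sigma_E(b)-c_1h|b|$ from $\varphi_b$ and $\psi_b$, and apply Lemma \ref{patch}. With $w=\kappa(\xi)+h\alpha\omega$, we take
\[
b(\xi)=k\min\big\{1,\tau(|w|-(1-c_1)h)_+\big\}\,w/|w|
\]
for $|\xi|\le16\delta$, and $b$ constant along rays beyond. The diagonal weight is at least $k(|w|-(1-c_1)h)_+-C$ on $B(0,8\delta)$, and at least $k\Theta/2$ elsewhere. The set $\{|w|\le(1-c_1)h\}$ lies in $K'=(1-c_1/4)hE$ if $\eta_0$ is small. So the diagonal weight is at least $c\mu D_{K'}-C$.
\end{proof}

\subsection{The Harnack inequality}
Let $\gamma\in(0,1]$ be the constant fixed in the next proof. For $s\ge\tau^{-1/8}$, we say that a set is \emph{$j$-regular at scale $s$} if each of its points $y$ is carried by $\overline B(y,2^{-\gamma i}s)$ at scale $s$ and level $j+i$, for all $0\le i\le J-j$. Changing $s$ by a bounded factor costs a bounded number of levels.

\begin{prop}\label{harnack}
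Let $G$ be a bounded connected open set, $G_1\subset G$ a ball and $G_2\Subset G$. There are $\eta,C>0$ such that the following holds after applying to the three sets any similarity, of ratio $s\ge\tau^{-1/10}$, which maps $G$ into $\Omega_0$. If $G_1$ is $j$-regular at scale $s$, and every $y\in G$ is carried by $\overline B(y,\eta s)$ at scale $s$ and level $j$, then $G_2$ is $(j+C)$-regular at scale $s$.
\end{prop}

\begin{proof}
Using a chain of small balls, we may assume that $s$ is small and that $G_1,G_2,G$ are balls of radii $s,2s,10s$ about a point $p$. Take $p$ as origin, $s$ as unit of length, and $\omega=\omega(p)$. For a large constant $m$ put
\begin{gather*}
h_i=2\eta4^m(1-c_0)^i,\qquad\rho_i(y)=h_i(R_i-|y|)^{-m},\\
R_0=4,\qquad R_{i+1}=R_i-(mh_i/\eta_0)^{1/(m+1)} .
\end{gather*}
If $\eta$ is small then $R_i\ge3$ for all $i$. We prove by induction that, for $|y|<R_i$,
\begin{equation}\label{ind}
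y+\rho_i(y)E\text{ carries }y\text{ at scale }R_i-|y|\text{ and level }j+C_1+C_0i .
\end{equation}
Note that $\rho_i(y)E\supset\overline B(0,\eta(1-c_0)^i)$. In particular \eqref{ind} holds for $i=0$ if $C_1\ge2$.

Assume \eqref{ind} for some $i$. Let $1\le|y_0|<R_{i+1}$ and $d=(R_i-|y_0|)/m$. Then $\rho_i(y_0)\le\eta_0d$. The gradient of $\log\rho_i$ at $y_0$ has length $1/d$, and its Hessian on $B(y_0,d)$ is $O(1/(md^2))$. So Proposition \ref{step} applies if $m$ is large in terms of $\alpha$. As $(1-c_0)\rho_i\le\rho_{i+1}$, it gives the case $i+1$ at $y_0$, with a constant $C_0\ge1$ which includes the change of scale from $d$ to $md$.

Now fix $\gamma$ by $2^{-\gamma C_0}=1-c_0$, and $C_1$ by $2^{-\gamma(C_1-2)}=\eta$. For $|y|<1$, statement \eqref{ind} then holds for all $i$ by the regularity of $G_1$. This completes the induction. For $|y|<2$ we have $\rho_i(y)\le C2^{-\gamma C_0i}$, and the proposition follows.
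\end{proof}

\section{Propagation of regularity}\label{s:prop}

Proposition \ref{harnack} requires carriers which are already somewhat small. We obtain them from two nearly tangent balls. The first ball comes from an argument of three-circles type.

\begin{lem}\label{zero}
Given $A\ge2$ and $0<\delta<1$, there are $R,C$ with the following property. If $B(z,2Rs)\subset\Omega_0$ and $B(z,s)$ is $j$-regular at scale $s$, then $\overline B(z,(1+\delta)|y-z|)$ carries $y$ at scale $s$ and level $j+C$ whenever $2s\le|y-z|\le As$.
\end{lem}

\begin{proof}
Let $\delta'$ be small in terms of $A$ and $\delta$. After raising $j$ by a constant, each $y'\in B(z,s)$ is carried by $\overline B(y',\delta's)$. Put $r=Rs$ and $g=\log\max(|x-z|/s,1)$. Let $k_0\le k\le k_1$, where $k_0=C\log\tau$ and $k_1=c\mu s$.

The weight $kg$ satisfies the local estimate required in Lemma \ref{extend}: use the unweighted estimate on $B(z,s)$, and \eqref{loc} after cutting off inside that ball. Also $|kg-k\log R|\le3k$ for $r/8\le|x-z|\le r$. We get Carleman pairs $(\varphi_k,\psi_k)$.

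Let $\|\e^{-\varphi_k}u\|\le1$. By \eqref{use}, $[u]_{y'}\le\tau^j$ for $|y'-z|\le(1-\delta')s$. By Lemma \ref{cone}, $[u]_{y'}\lesssim R^k\e^{C_2k}$ on $B(z,r)$, with $C_2$ independent of $R$. Cut $Tu$ off in the shells $(1-2\delta')s<|x-z|<(1-\delta')s$ and $r/16<|x-z|<r/8$, and apply \eqref{loc} with the weight $-\phi$, where
\[
\phi=(1+\delta')k\log\frac{|x-z|}{(1-2\delta')s}.
\]
On the support of the cutoff, $\phi\ge kg\ge0$. On the outer shell $\e^\phi\ge R^k\e^{C_2k}$, provided $R$ is large. Hence, with $\varrho=(1+\delta)|y-z|$,
\[
N_y(\varphi_k)\lesssim\tau^j\e^{\phi(y)}\le\tau^j(\varrho/s)^k .
\]
Subtract $k\log(\varrho/s)$ from the weights. Apply Lemma \ref{patch}, with $k(\xi)$ passing from $k_0$ on $B(z,\varrho)$ to $k_1$ off $B(z,\varrho+1/\tau)$. The diagonal weight is at least $c\mu D_{\overline B(z,\varrho)}-C\log\tau$.
\end{proof}

\subsection{Interior points}

\begin{prop}\label{interior}
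Every compact subset of $\Omega_0$ is $j$-regular at scale $1$, with $j$ independent of $\tau$ and of the potentials.
\end{prop}

\begin{proof}
Call an open set good if its compact subsets have this property. The ball $U_0$ is good, because $Tu=0$ there. Let $U$ be the component containing $U_0$ of the largest good subset of $\Omega_0$, and suppose that $U\ne\Omega_0$. Then some open ball $B_*\subset U$ has a boundary point $p\in\Omega_0\setminus U$. Let $\nu$ be its inner unit normal at $p$. Fix $r$ with $B(p,4r)\subset\Omega_0$, and a path in $U$ from the centre of $B_*$ to the centre of $U_0$. We will fix small constants $\delta,\delta',s,h$, in this order. All the levels below are bounded.

For $y\in B(p,s)$ put $z_1=y+4s\nu$ and $z=y+12s\nu$. The balls $B(z_1,2s)$ and $B(z,2s)$ lie in a fixed compact subset of $B_*$. By Lemma \ref{zero},
\[
K_1=\overline B(z_1,4(1+\delta)s)
\]
carries $y$. Join $z$ to the centre of $B_*$ by a segment and continue along the fixed path. The resulting path stays at distance at least $11s$ from $y$. Let $\Gamma_t$ be its $t$-neighbourhood, and put $W=B(z,s)\cup\Gamma_h$ and $W'=B(z,s/2)\cup\Gamma_{h/2}$. Choose $h\le\delta's$ so that the $4h$-neighbourhood of $W$ lies in a fixed compact subset of $U$. We claim that $y$ is also carried by
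\[
K_2=\R^n\setminus\big(B(z,\varrho)\cup\Gamma_{h/4}\big),\qquad\varrho=12(1-\delta)s .
\]

Let $g$ equal $\log(|x-z|/s)$ for $s/4\le|x-z|\le r$, extended continuously by constants inside and outside. Let $k_0\le k\le k_1$, where $k_0=C\log\tau$ and $k_1=c\tau$, and let $\sigma=2k_1\max|g|$. For $C_3$ large,
\[
\varphi_k=-kg+C_3\sigma\mathbf 1_W,\qquad\psi_k=-kg+\sigma\mathbf 1_{W'}
\]
form a Carleman pair. On $W'$ this follows from Lemma \ref{path}, which gives $\|H\|_{1,W'}\lesssim\e^{C\sigma}\|P_1H\|_W+\e^{-2\sigma}\|P_1H\|$. Off $W'\cup B(z,r)$ the weight $\psi_k$ is at most $\inf\varphi_k$, and the unweighted estimate suffices. On the remaining set use \eqref{loc}, cutting off inside $B(z,s/2)$ and outside $B(z,r)$.

Let $\|\e^{-\varphi_k}u\|\le1$. Take $\chi$ equal to $1$ on the $h$-neighbourhood of $W$ and supported in its $2h$-neighbourhood. Each $y'\in\supp\nabla\chi$ is carried by $\overline B(y',h/2)$. So if $c$ is small, \eqref{use} gives $[u]_{y'}\lesssim\e^{-kg(y')+\delta'k}$. Therefore $w=(1-\chi)Tu\in X_2$ satisfies
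\[
\|\e^{kg}P_2w\|\lesssim\e^{\delta'k},\qquad w=0\text{ on }B(z,s).
\]
Apply Lemma \ref{extend}, on $X_2$, to the weight $(1-\delta')kg_+$ on $B(z,r)$. Off $B(z,r/8)$ the resulting weight on $P_2w$ is at most $(1-\delta')k\log(r/s)+Ck$, with $C$ independent of $s$. This is at most $kg$ if $s$ is small. It follows that
\[
N_y(\varphi_k)\lesssim\e^{\delta'k}12^{-(1-\delta')k}\le(\varrho/s)^{-k}.
\]
Add $k\log(\varrho/s)$ to the weights. Apply Lemma \ref{patch}, with $k(\xi)$ passing from $k_1$ on $B(z,\varrho-1/\tau)$ to $k_0$ off $B(z,\varrho)$. The diagonal weight is at least $c\tau\dist(\cdot,K_2)-C\log\tau$. This proves the claim.

Now let $O=B(y+8s\nu,(8-13\delta)s)\Subset B(z,\varrho)$ and $K_1'=B(z_1,(4+8\delta)s)$. Expanding the squares shows that $K_1'\setminus O\subset B(y,20\sqrt\delta\,s)$. From a point of $\partial O\setminus K_1'$, follow a meridian to the pole of $O$ opposite to $y$; the distance to $z_1$ increases on the way. Then follow the axis to $z$, and the path to $U_0$. This route stays away from $K_1\cup K_2$. By Lemma \ref{cut}, $\overline B(y,30\sqrt\delta\,s)$ carries $y$.

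Finally apply Proposition \ref{harnack} to $G=B(p,s)$, $G_1=B(p+s\nu/2,s/4)$ and $G_2=B(p,s/2)$. Its constant $\eta$ does not depend on $s$, so we may choose $30\sqrt\delta\le\eta$ at the outset. Then $B(p,s/2)$ is good, which contradicts $p\notin U$.
\end{proof}

\subsection{Approaching the boundary}
Let $V=\{y\in\Omega:\dist(y,Y_2)>\delta_1\}$, where $0<3\delta_1<\dist(Y_1,Y_2)$.

\begin{prop}\label{local}
Let $h=\tau^{-\gamma/30}$. There are $c_2,C>0$ such that, for all $y\in V$ with $\dist(y,\partial\Omega)\ge\tau^{-c_2}$,
\begin{equation}\label{localest}
[u]_y\le\tau^C\|u\|_{B(y,h)}+\e^{-\sqrt\tau}\|u\|,\qquad u\in S_1 .
\end{equation}
\end{prop}

\begin{proof}
Let $A=10/\beta$. We first show that for some large $R$ and $C$ the following holds at scale $s$: if $B(z,Rs)\subset\Omega_0$ and $B(z,s)$ is $j$-regular, then $B(z-As\omega(z),s)$ is $(j+C)$-regular.

The second ball is relatively compact in
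\[
G=B(z,s)\cup\{z-t\nu:0<t<2As,\ |\nu|=1,\ |\nu-\omega(z)|<\beta\}.
\]
Let $y=z-t\nu\in G$ with $t\ge s$, and let $\delta$ be small. If $R$ is large, Lemma \ref{zero} applied to $B(z,s/2)$ shows that $K_1=\overline B(z,(1+\delta)t)$ carries $y$. Moreover $s$ is small, so $|\nu-\omega(y)|\le2\beta$. By \eqref{pointed}, $\mathcal C_y$ lies near $y$ in the half-space $\ip{x-y}\nu\le0$.

Apply Lemma \ref{cut} with $K_2=\mathcal C_y$ and $O=B(y+2t\nu,(2-\delta)t)$. As before, $B(z,(1+2\delta)t)\setminus O\subset B(y,C\sqrt\delta\,t)$. From the other points of $\partial O$, follow a meridian to $y+(4-\delta)t\nu$, where $\ell$ exceeds its supremum on $K_1\cup K_2$ by $ct$. So $\overline B(y,C\sqrt\delta\,t)$ carries $y$ at level $j+C$. The points of $B(z,s)$ have small carriers by regularity. If $\delta$ is small, Proposition \ref{harnack} now proves the assertion.

Let $r(x)=\dist(x,\partial\Omega_0)$. Near $Y_1$ the domain $\Omega_0$ coincides with $\Omega_1$, and $\omega$ points strictly into it. So for $y\in\Omega$ close to $Y_1$, the function $r$ increases at a definite rate along the segment $y+t\omega(y)$, $0\le t\le t_0$, on which $\omega$ is constant. Put
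\[
z_0=y,\qquad s_i=r(z_i)/R,\qquad z_{i+1}=z_i+As_i\omega(y).
\]
Then $(1+c)s_i\le s_{i+1}\le2s_i$. After $O(1+|\log r(y)|)$ steps the ball $B(z_i,s_i)$ lies in a fixed compact subset of $\Omega_0$. We start there with Proposition \ref{interior} and go back along the chain. This shows that $y$ is $C(1+|\log r(y)|)$-regular at scale $r(y)/R$.

The other points of $V$ lie in a compact subset of $\Omega_0$, so the same is true for them. If $r(y)\ge\tau^{-c_2}$ with $c_2$ small, then $y$ is $J/2$-regular. At level $J$ it is thus carried by the ball of radius $\tau^{-\gamma/20}r(y)/R$, and Lemma \ref{PL} gives \eqref{localest}.
\end{proof}

\section{From the transfer operator to the potential}\label{s:end}

\subsection{Special solutions}
We use solutions of the type constructed in \cite{KSU,NS}. Take $z\in Z$ and a line through $z$ which misses $\overline{\Omega_1\cup\Omega_2}$. In orthonormal coordinates $(x_1,x')$ centred at $z$, with this line as first axis, put
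\[
\Psi=\pm\log(x_1+i|x'|),\qquad v_t=|x'|^{1-n/2}\e^{t\Psi},\qquad1\le t\le\tau .
\]
Then $\re\Psi=\ell_z$, and $\Delta v_t$ is $|x'|^{-2}v_t$ times a constant depending only on $n$. Green's formula and \eqref{carl} give $|\int v_tP_1H|\le Ct^{-1/2}\|\e^{t\ell_z}P_1H\|$ on $X_1$. By the Hahn--Banach theorem, and then by \eqref{carl} on $X_2$, there is $u_t\in S_1$ with
\begin{equation}\label{cgo}
\begin{gathered}
u_t=v_t(1+R_t),\qquad Tu_t=v_tW_t,\\
t^{1/2}\|R_t\|+t\|W_t\|+\|\nabla W_t\|\le C .
\end{gathered}
\end{equation}

Fix $y\in\overline\Omega$. As $z$ and the line vary, $\nabla\Psi(y)$ covers an open subset of the cone $\{\zeta\in\C^n:\zeta^2=0\}$. This cone is irreducible because $n\ge3$, and the powers $\ip\zeta x^k$ with $\zeta^2=0$ span the harmonic polynomials. Hence, for any integer $K$, the Taylor polynomials of degree less than $K$ of the functions $\exp\ip{\nabla\Psi(y)}x$ span the harmonic polynomials of degree less than $K$. By compactness, finitely many phases $\Psi_i$ suffice for all $y\in\overline\Omega$, with uniformly bounded coefficients.

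\subsection{End of the proof of Theorem \ref{main}}
Write $|f|_{y,\varrho}$ for the quadratic mean of $f$ on $B(y,\varrho)$. Let $h$ and $c_2$ be as in Proposition \ref{local}, with $c_2<\gamma/60$. We will fix $K$ large and then $\vartheta$ small. Consider the radii $\varrho=\vartheta^kh^{1/2}\ge h$, $k=0,1,\dots$. Call $y\in V$ \emph{typical} if $\dist(y,\partial\Omega)\ge\tau^{-c_2}$ and, for all these radii and all the phases $\Psi_i$,
\[
|R_{1/\varrho}|_{y,\varrho}\le\varrho^{1/4},\qquad|W_{1/\varrho}|_{y,1/\tau}\le\varrho^{1/2}.
\]
By \eqref{cgo} and Chebyshev's inequality, the other points of $V$ form a set of measure at most $C\tau^{-c}$.

Let $y$ be typical and let $\varrho$ be one of the radii. Let $U_i=u_{1/\varrho}/v_{1/\varrho}(y)$ be the normalised solution with phase $\Psi_i$. Then
\[
\big|U_i-\e^{\ip{\nabla\Psi_i(y)}{\cdot-y}/\varrho}\big|_{y,\varrho}\le C\varrho^{1/4},\quad
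|TU_i|_{y,1/\tau}\le C\varrho^{1/2},\quad\|U_i\|\le\e^{C/\varrho}.
\]
On $B(y,\varrho)$, any $u\in S_1$ differs from a harmonic function by at most $C\varrho^2|u|_{y,\varrho}$ in quadratic mean. Matching the Taylor polynomial of that function gives numbers $a_i$ with $|a_i|\le C|u|_{y,\varrho}$ and
\[
\Big|u-\sum a_iU_i\Big|_{y,\vartheta\varrho}\le C\big(\vartheta^K+\vartheta^{-n/2}\varrho^{1/4}\big)|u|_{y,\varrho}\le\vartheta^{K-1}|u|_{y,\varrho}.
\]
The remainder lies in $S_1$, so we can repeat this, in the manner of Campanato, from the radius $h^{1/2}$ down to the last one. We obtain $u=u'+u''$ with
\[
|Tu'|_{y,1/\tau}\le Ch^{1/4}|u|_{y,\sqrt h},\qquad\|u'\|\le\e^{C/h}|u|_{y,\sqrt h},
\]
and $|u''|_{y,h}\le Ch^{(K-1)/2}|u|_{y,\sqrt h}$. Apply \eqref{localest} to $u''$. The power of $\tau$ there does not depend on $K$, and $1/h\le\tau^{1/30}$. So for $K$ large,
\begin{equation}\label{small}
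|Tu|_{y,1/\tau}\le Ch^{1/4}|u|_{y,\sqrt h}+\e^{-\sqrt\tau/2}\|u\|.
\end{equation}

Take $u=u_t$, for one fixed phase and $t\le h^{-1/2}$. Extend $W_t\in H^1_0(\Omega_2)$ by zero, and let $\widetilde W(y)$ be its mean on $B(y,1/\tau)$. By \eqref{small}, the $L^2$ norm of $\widetilde W$ on the typical set is at most $Ch^{1/4}$. By \eqref{cgo}, $\widetilde W$ is bounded in $L^{2n/(n-2)}$ and $\|W_t-\widetilde W\|\le C/\tau$. H\"older's inequality on the rest of $V$ then gives $\|W_t\|_V\le C\tau^{-c}$, uniformly in $t$.

By Lemma \ref{T}, $q(1+R_t)$ equals $v_t^{-1}P_2(v_tW_t)$ up to a negligible error. The operator $v_t^{-1}P_2v_t$ has principal part $-\Delta$, and its lower order coefficients are $O(t)$. Integrating by parts,
\[
\Big|\int q\phi\Big|\le C\big(t^{-1/2}+t\tau^{-c}\big)\|\phi\|_{H^2},\qquad\phi\in C_0^\infty(V).
\]
We take for $t$ a small power of $\tau$. The other sign of $\ell$ gives the same bound with $Y_1$ and $Y_2$ exchanged. By a partition of unity, $|\int q\phi|\le C\tau^{-c}\|\phi\|_{H^2}$ for all $\phi\in C_0^\infty(\Omega)$.

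For $\phi\in H^2(\R^n)$, cut off at distance $\delta$ from $\partial\Omega$. Since $q$ is bounded, this gives $\|q\|_{H^{-2}}\le C(\delta^{1/2}+\delta^{-2}\tau^{-c})$. We optimise in $\delta$ and interpolate with the $L^2$ bound to get $\|q\|_{H^{-1}}\le C\tau^{-c}$. With $\tau=|\log\eps|^{1/2}$ this is \eqref{mainH}. If $\eps=0$ we let $\tau\to\infty$, and if $\eps$ is not small the estimate is trivial.

Finally let $q_1,q_2\in\mathcal K(M,\lambda,p)$. Mollifying at scale $\delta\le1$ gives
\[
\|q\|_{L^p}\le C\delta^\lambda+C\delta^{-1-n/2}|\log\eps|^{-\theta}.
\]
Choose $\delta=|\log\eps|^{-2\theta/(n+4)}$. This proves \eqref{mainL}, after replacing $\theta$ by $2\theta/(n+4)$. \qed

\end{document}
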